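\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\St}{\mathsf S}
\DeclareMathOperator{\med}{med}

\title[Time-periodic behaviour with nearest-neighbour rates]{Time-periodic behaviour in two-dimensional nearest-neighbour particle systems with positive rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Interacting particle systems, periodic behaviour, attractor, positive rates, Toom's rule}
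\subjclass{Primary 82C22; Secondary 60K35}

\begin{document}

\begin{abstract}
For every $d\ge2$ we construct an interacting particle system on $\Z^d$ with finite local state space and strictly positive, translation-invariant, nearest-neighbour rates whose measure-valued dynamics has periodic orbits of every period $T\ge1$. Earlier examples of time-periodic behaviour have unbounded range and, in the plane, slowly decaying interactions. Hence the theorem of Mountford and Ram\'irez--Varadhan, that all limit points of a finite-range system are stationary, holds in dimension one and in no other. The measures on our orbits are not claimed to be translation invariant.
\end{abstract}

\maketitle

\section{Introduction and motivation}

Let $\Omega_0$ be a finite set. An interacting particle system is a Markov process on $\Omega=\Omega_0^{\Z^d}$ with generator
\[
\mathscr Lf(\eta)=\sum_{x\in\Z^d}\sum_{\xi_x\in\Omega_0}c_x(\eta,\xi_x)\,[f(\xi_x\eta_{x^c})-f(\eta)]
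\]
and semigroup $(S(t))_{t\ge0}$, see \cite{Lig}. Its rates are \emph{positive} if they are bounded away from zero. They are \emph{nearest-neighbour} if $c_x$ depends on $\eta$ only at $x$ and the $2d$ adjacent sites. Write $\mathscr S$ for the set of stationary measures, $\mathscr O$ for the set of $\nu$ with $\nu S(T)=\nu$ for some $T>0$, and $\mathscr A$ for the set of weak limit points of trajectories $\mu S(t)$ as $t\to\infty$. Then $\mathscr S\subset\mathscr O\subset\mathscr A$, and for finite Markov chains the three sets agree. We answer the following question.

\begin{enumerate}[\bfseries (Q)]
\item In which dimensions does $\mathscr A=\mathscr S$ hold for all finite-range systems?
\end{enumerate}

For $d=1$ it does, by the work of Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV}. Jahnel and K\"oppl \cite{JK26} recently extended this to exponentially decaying interactions. In \cite{JK25} they excluded periodic orbits for reversible short-range systems in $d=1,2$.

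In the other direction, Jahnel and K\"ulske \cite{JKu} obtained non-degenerate systems with $\mathscr O\ne\mathscr S$ in $d\ge3$ by discretising a rotating XY model. Jahnel and K\"oppl \cite{JK24} did so in $d=1,2$, starting from couplings $|x-y|^{-\alpha}$ with $d<\alpha<2d$. All these systems have unbounded range. Section~5 of \cite{JK24} asks for an example of finite range, and whether the one-dimensional theorem extends to the plane. In \cite{JK26} the short-range planar case is described as open, and as believed to resemble $d=1$; see also the heuristics in \cite{GMSB}. We know of no earlier finite-range example with positive rates in any dimension. In discrete time such examples are easy to obtain from Toom's rule, see e.g.\ \cite{MZYZ}, but there the synchronous update already supplies a perfect clock.

\begin{theorem}\label{thm:main}
Let $d\ge2$. There are an interacting particle system on $\Z^d$ with finite local state space and positive, translation-invariant, time-homogeneous, nearest-neighbour rates, and a function $\chi\colon\Omega_0\to\{-1,0,1\}$, with the following properties.
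\begin{enumerate}[(a)]
\item For every real $T\ge1$ there is a family $(\nu_t)_{t\in\R}$ of probability measures with minimal period $T$ such that
\[
\nu_tS(s)=\nu_{t+s}\qquad\text{for all }t\in\R,\ s\ge0 .
\]
\item There is an initial measure $\mu$ such that, for every sequence $(v_j)_{j\ge0}$ in $\{\pm1\}$, some limit point $\nu$ of $(\mu S(t))_{t\geq 0}$ satisfies $\nu S(j)[\chi(\eta_0)=v_j]\ge0.99$ for all $j\ge0$.
\end{enumerate}
In particular, $\mathscr S\subsetneq\mathscr O\subsetneq\mathscr A$.
\end{theorem}

So the answer to \textbf{(Q)} is: exactly for $d=1$. Compared with the planar periodic orbit of \cite[Theorem 1.1]{JK24}, power-law interactions are replaced by nearest-neighbour ones, and local irreducibility by positivity of all rates.

Two features of the long-range examples are not retained. We do not obtain uniqueness of the translation-invariant stationary measure. Also, although the rates are translation invariant, we exhibit the oscillation only around a distinguished site. Whether a finite-range system can have a periodic orbit of translation-invariant measures remains open.

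The proof uses no Gibbs measures. Its error-correcting part builds on Toom's rule \cite{Too}, von Neumann's redundancy \cite{vN} and G\'acs's hierarchical simulation \cite{G89,G01}. Closest to this part is the recent automaton of D\"unnweber, Styliaris and Trivedi \cite{DST}, which also protects addresses and programs by Toom's rule on every level. These works concern the reliability of storage and computation. We also need to control the physical time at which things happen, up to a bounded error and forever. All the error-correction statements that we use are proved below.

\subsection{Organisation of the manuscript}
Section~\ref{sec:overview} describes the mechanism informally. Section~\ref{sec:strategy} contains the construction and the intermediate statements, which are proved in Section~\ref{sec:proofs}. Section~\ref{sec:outlook} lists open problems.

\section{Construction overview}\label{sec:overview}

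The origin does not generate the oscillation. It receives it from infinity through a planar circuit that we call the \emph{antenna}. The wires of the antenna carry signals with values $\pm1$, and a change of value is called an \emph{edge}. An edge that travels a distance $\lambda$ acquires a timing error of about $\sqrt\lambda$. On the other hand, a suitable order statistic of $m$ independent edges is about $\sqrt m$ times more precise than each of them.

Only about $\lambda$ wires cross a circle of radius $\lambda$, so averaging over different wires just fails to beat the error. But one wire can carry many edges, and successive edges meet independent noise. With delay lines we can therefore also average over time, and this leaves a power of $\lambda$ to spare. The antenna consists of stages, each of which turns many slow and imprecise signals into fewer, faster and more precise ones. The mean delays are not explicit, but they are deterministic, and we correct for them by control signals which also come from infinity.

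The rates are translation invariant and positive, so the antenna must be stored in the configuration and protected against noise. For this we build a hierarchy of networks of gates, each simulating the next with a much smaller error rate. Remote stages run on high levels. A simulated gate has no definite value while it switches, and along a wire these periods could grow linearly. A special gate, the \emph{filter}, prevents this. Finally, the signal dynamics is monotone and symmetric under a change of sign. Monotonicity yields concentration of travel times, and symmetry makes rising and falling edges equally fast.

\section{Strategy of proof}\label{sec:strategy}

\subsection{Setting and notation}
It suffices to treat $d=2$, since for $d>2$ we can run independent copies in parallel planes. For a large even integer $A$ put
\[
\kappa_k=2^{k^4},\quad \rho_k=2^{k^5},\quad Q_k=\rho_k^A,\quad L_k=\prod_{j<k}Q_j,\quad r_k=\kappa_kL_k,\quad \delta_k=\exp(-2^{\sqrt k}).
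\]
Each of $2^{k^3},\kappa_k,\rho_k,L_k,1/\delta_k$ eventually exceeds every fixed power of its predecessor in this list. Exponents written as $\rho_k^{O(1)}$ will not depend on $A$, and we choose $A$ so that all these quantities are at most $Q_k^{1/10}$. We then fix a large $k_0$ and consider only $k\ge k_0$. Constants $C$ and $O(\cdot)$ do not depend on $k_0$, on $k$, or on the top level $k_1$ introduced below.

We rescale the lattice to $L_{k_0}\Z^2$. A \emph{$k$-cell} is a square of the standard partition of side $L_k$, so that $k_0$-cells are sites. Space-time carries the maximum norm, and $B(Z,r)$ is the closed $r$-neighbourhood of $Z$.

\subsection{Networks and the particle system}\label{sec:networks}
A \emph{network of level $k$} has the same finite set of gates in every $k$-cell. Each gate reads at most three gates from its own cell and the four adjacent ones. \emph{Static} gates take values $\pm1$ and compute Boolean functions of static gates. \emph{Signal} gates take values in $\{-1,0,1\}$ and are of four types:
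\begin{itemize}
\item the constant $0$;
\item the median $\med(x,y,z)$ of three signals, which includes copying;
\item the \emph{switch}, in which a static input selects one of two signals;
\item the \emph{filter}, with signal inputs $x,p,o$.
\end{itemize}
Gates other than filters are called \emph{plain}. At each time a gate $g$ has a lower and an upper value. We write $g=v$ if both equal $v$, and $g\neq v$ otherwise. The \emph{rules} for $g$ at time $t$ are the following, where $v\in\{\pm1\}$.

\begin{enumerate}
\item[\textbf{(P)}] If $g$ is plain and its inputs stay in a product of intervals during $[t-\tau_k,t-L_k]$, then at time $t$ it lies between the minimum and the maximum of its function on that product.
\item[\textbf{(F1)}] If $g$ is a filter and $x=p=v$ on $[t-W_k,t]$, or $x=o=v$ on $[t-W_k,t]$, then $g=v$ at $t$. If $x=p=o=0$ on this interval, then $g=0$ at $t$.
\end{enumerate}
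If $g$ is a filter with $p=v$ and $o=-v$ on $[t-W_k,t+W_k]$, we require in addition:
\begin{enumerate}
\item[\textbf{(F2)}] If $x=v$ on $[t-\tau_k,t]$, then $g=v$ on $[t,t+D_k]$.
\item[\textbf{(F3)}] If $g\ne-v$ at $t$, then $g=v$ on $[t',t'+D_k]$ for some $t'\in[t-W_k,t+\tau_k]$.
\end{enumerate}
Thus, whatever $x$ does, a filter that reacts at all emits a long definite pulse. The parameters start from $\tau_{k_0}=2L_{k_0}$, $D_{k_0}=2^{k_0}\tau_{k_0}$, $W_{k_0}=5D_{k_0}$, and will satisfy
\begin{equation}\label{eq:par}
\tau_k\le2^{O(k)}L_k,\qquad 2^k\tau_k\le D_k\le W_k\le 2^{O(k)}D_k,\qquad W_k\le2^{O(k^2)}L_k .
\end{equation}

Networks $\cN_k$ are defined in Section~\ref{sec:hierarchy}. The particle system realises $\cN_{k_0}$, and we drop the index $k_0$ while describing it. The state of a site is a finite list of registers, updated by independent Poisson clocks of rate $2N/L$.

A plain gate is a chain of $3N$ registers, each with its own clock. The first evaluates the function of the gate, each later one copies its predecessor, and the last is the output. A filter has one clock, an output register, and two counters $c^\pm\in\{0,\dots,N'\}$, where $N'=6ND/L$. At a ring, $c^\pm$ is set to $N'$ if $\pm x\ge0$, and to $\max(c^\pm-1,0)$ otherwise. The output is then set to $-1$ if $c^+=0$, to $+1$ if $c^-=0$, and to $p$ otherwise. Finally, at rate $\varepsilon>0$ the whole state of a site is replaced by a uniformly chosen one.

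These rates are positive, translation invariant and nearest-neighbour. We call the clocks and replacements together the \emph{noise}, and define it for all $t\in\R$. Order the signal registers and $c^+$ naturally, and $c^-$ in reverse. The following properties are immediate.
\begin{enumerate}
\item[\textbf{(M)}] The static registers evolve autonomously. Given them, every update is monotone in the other registers.
\item[\textbf{(S)}] The dynamics is invariant in law under negating all signal registers and exchanging $c^+$ with $c^-$.
\end{enumerate}

Call $(x,t)$ a \emph{fault} if one of the following happens at the site $x$ within time $10W$ of $t$: a replacement occurs; the delay through a chain lies outside $[L,2L]$; a filter clock is silent for time $L$; or $N'$ consecutive waiting times of a filter clock have a sum outside $[2D,4D]$. Away from faults all four rules hold. For \textbf{(F3)} with $v=1$, take for $t'$ the last time at which $c^+$ was set to $N'$. By the law of large numbers, the probability that a given ball of radius $r_{k_0}$ contains a fault tends to zero as $N\to\infty$ and $\varepsilon\to0$.

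\subsection{Sparse faults and Toom's rule}
We sort the faults into scales, following \cite{G01,DRS}. A point $z\in r_{k_0}\Z^3$ is \emph{$k_0$-bad} if $B(z,r_{k_0})$ contains a fault. A point $z\in r_{n+1}\Z^3$ is \emph{$(n+1)$-bad} if $B(z,2r_{n+1})$ contains two $n$-bad points at distance more than $6r_n$. Being $n$-bad depends only on the noise within distance $3r_n$. Put
\[
\cB=\bigcup_{n\ge k_0}\ \bigcup_{z\ n\text{-bad}}B(z,L_n^{21}).
\]
A space-time set is \emph{$k$-calm} if it meets no connected component of $\cB$ of diameter at least $L_k$.

\begin{lemma}\label{lem:sparse}
For $N$ large and $\varepsilon$ small the following hold.
\begin{enumerate}[(i)]
\item Almost surely, every bounded set meets only finitely many of the balls forming $\cB$, and there are $r_{n+1}$-separated sets $Z_n$ of $n$-bad points such that all faults lie in $\bigcup_nB(Z_n,8r_n)$.
\item A given set of diameter at most $L_k^{20}$ is $k$-calm with probability at least $1-\delta_k$.
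\end{enumerate}
\end{lemma}

We fix such $N$ and $\varepsilon$. The next lemma is a deterministic form of the stability of Toom's rule, allowing for delays. A \emph{predecessor} of $(x,t)\in\Z^2\times\R$ is a point of $\{x,x+e_1,x+e_2\}\times[t-K,t-1]$.

\begin{lemma}\label{lem:toom}
Let $K\ge100$. For $n\ge k$ let $Z_n\subset\R^3$ be $s_n$-separated, and let $b_n\ge1$ satisfy $b_{n+1}\ge K^4b_n$ and $\sum_nb_n/s_n\le K^{-4}$. Assume that the union of balls $F=\bigcup_nB(Z_n,b_n)$ is locally finite. Let $E\subset\Z^2\times[t_0,\infty)$ be such that every point of $E\setminus F$ has predecessors in $E$ at two different sites. Then $E\subset\bigcup_nB(Z_n,K^2b_n)$.
\end{lemma}

\subsection{The hierarchy}\label{sec:hierarchy}
Write $Q=Q_k$, and call $k$-cells \emph{cells} and $(k+1)$-cells \emph{blocks}.

\subsubsection{The network $\cN_k$}
It has four parts. In each of them, signal gates that are not in use are switched to the constant $0$.

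\emph{Address.} Every cell stores a word whose ideal value is its position, counted in cells, modulo $3L_k^{20}$. It is recomputed as the bitwise majority of the cell's own word, the eastern word minus $e_1$, and the northern word minus $e_2$. The address determines the column and row of the cell in its block, and the position of the block modulo~$3$.

\emph{Program.} For $0\le j<Q$, the cell $(j,j)$ of every block stores a word of $O(\log Q)$ bits, whose ideal value is the same in all blocks. It is recomputed as the bitwise majority of three words. The first is copied along row $j$ from the block to the east, the second along column $j$ from the block to the north, and the third is its own word after a round trip through column $j$ of its block. These lines are steered by the addresses alone. Every cell of row $j$ reads word $j$ off the first line.

\emph{Crossbar.} The cell $(j,j)$ also serves as \emph{slot} $j$. Word $j$ specifies the type of this slot and up to three inputs, which are slots of the same or adjacent blocks. The output of slot $i$ is copied along column $i$ through its own block and the blocks above and below. An input of slot $j$ is picked off such a column where it crosses row $j$, and is copied along row $j$ to the slot. This takes a bounded number of tracks per cell, indexed by the sort of the value, the number of the input, and the block modulo $3$.

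The type of a slot is a plain gate or a \emph{stretcher}. A stretcher sends its inputs $x,p,o$ on a round trip through column $j$ of its block, on which $x$ passes through a filter at every step. All tracks along columns are steered by the addresses alone. Consequently, a wrong word $j$ affects only slot $j$.

\emph{Antenna part.} Every cell has $\rho_k^{O(1)}$ further signal gates of each type. Trees of switches choose their inputs among such gates in the same and adjacent cells, the slot output of the cell, and $0$. These switches are steered by a static circuit of size $\rho_k^{O(1)}$, which reads the address and produces the layout of Section~\ref{sec:antenna}.

In total, $\cN_k$ has $\rho_k^{O(1)}$ gates per cell.

\subsubsection{The program that simulates $\cN_{k+1}$}
Each gate of $\cN_{k+1}$ is represented by nine slots, its \emph{replicas}. Whenever a gate is read, the reader takes its own median of the nine replicas. A median of nine is a fixed composition of medians of three, as one sees by iterating the identity
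\[
f(x,y,z,\dots)=\med\big(f(x,x,z,\dots),f(x,y,y,\dots),f(z,y,z,\dots)\big)
\]
for monotone Boolean $f$ and passing to three values by thresholding. Each replica of a plain gate applies that gate to such medians.

For a filter, write $a\vee b=\med(a,b,p)$ and $a\wedge b=\med(a,b,o)$. Write $\St(a)$ for a stretcher with inputs $a,p,o$, and put $\St^1=\St$ and $\St^j(a)=\St(a)\vee\St^{j-1}(\St(a))$. Let $J=\lceil C_0W_k/D_k\rceil$ for a large constant $C_0$. A \emph{round} maps nine lines $x_i$ to nine lines $y_i$ by
\begin{equation}\label{eq:round}
\begin{aligned}
X_i&=\St(x_i),\qquad V_i=\St^J(X_i),\qquad Y_l=\St(\med(X_1,\dots,X_9))\quad(l=1,2,3),\\
y_i&=\med(V_1,\dots,V_9)\wedge(Y_1\vee Y_2\vee Y_3).
\end{aligned}
\end{equation}
Each line $i$ and each \emph{leader} $l$ uses its own slots. The filter is simulated by reading $x$ on nine lines, applying three rounds in succession, and applying $\St^J$ to each line. The task resembles short-pulse filtration in circuit theory \cite{FNS}. The use of several rounds, one of which has reliable leaders, is borrowed from consensus protocols \cite{BGP}.

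We place these $\rho_k^{O(1)}$ elements in slots in $[0,Q/4]$. Every connection passes through its own copying slot in $[Q/2,3Q/4]$, which we regard as part of the element it feeds. Only indices divisible by $\sqrt Q$ are used. Each connection then passes through between $Q$ and $CQ$ gates. Let $\theta_k=CQ\tau_k$ bound the delay from the replicas of the inputs of a plain gate to its own replicas.

A gate of level $k+1$ is said to be \emph{at least $a$ at time $t$} if some seven of its replicas are at least $a$ throughout $[t-\theta_k,t]$, and likewise for ``at most $a$''. This defines the lower and upper values on all levels as increasing functions of the registers.

\subsubsection{Runs}
Fix a top level $k_1>k_0$. On the levels $k<k_1$ the ideal program is the one just described, and on level $k_1$ all slots are the constant $0$. This assigns an ideal value to every static gate of every level. The rates do not depend on $k_1$.

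To \emph{force} a gate means to force its nine replicas or, on level $k_0$, to overwrite its output register by a given function of time. A \emph{run} is the process in which finitely many gates of the antenna are forced, started at some time from an \emph{equilibrium}. By this we mean that static gates are ideal, signal gates unrelated to the antenna are $0$, and the others are at a fixed point for the initial forced values.

\begin{proposition}\label{prop:hierarchy}
There are parameters satisfying \eqref{eq:par} such that, in every run and for $k_0\le k\le k_1$, the unforced gates of level $k$ obey their rules outside $\bigcup_{n\ge k}B(Z_n,2^{O(k^2)}r_n)$, and the addresses and programs of level $k$ are ideal outside $\bigcup_{n\ge k}B(Z_n,r_{n+1})$.
\end{proposition}

In particular, level $k$ works without error on a $k$-calm set. There, every single replica of a plain gate of level $k+1$ obeys \textbf{(P)}.

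\subsection{The antenna}\label{sec:antenna}
The antenna has stages $s$ with $Ak_0\le s<A(k_1+1)$. Stage $s$ is built on level $k=\lfloor s/A\rfloor$, and we omit the index $k$ where possible. Put $\Pi_s=\prod_{j<s}\rho_{\lfloor j/A\rfloor}$, so that $L_k\le\Pi_s\le L_{k+1}$. For a parameter $\gamma\in[1,2]$, which does not enter the layout, set
\begin{gather*}
H=L_{k+1},\qquad w=\kappa H,\qquad n=\rho^{10},\qquad \lambda_s=\Pi_s^{18},\qquad \sigma=Q^6\Pi_s^{19/2},\\
G_s=\gamma\,\Pi_s^{10},\qquad \Sigma_s=G_s/\rho,\qquad \Delta=n\Sigma_s=G_{s+1}/\rho .
\end{gather*}
Here $G_s$ will be the spacing of the edges that leave stage $s$, and $\Sigma_s$ their precision. Note that
\begin{equation}\label{eq:scales}
Q^5w\le\sigma,\qquad Q\sigma\ll\Sigma_s,\qquad\Sigma_{s+1}\le\Delta,\qquad QG_{s+1}\ll\lambda_s,\qquad\lambda_{s+1}\le L_k^{19}.
\end{equation}

\subsubsection{Wires and nodes}
In stage $s$ we call the $(k+1)$-cells \emph{tiles}. A \emph{wire} is a path of tiles with one \emph{repeater} per tile, each reading the output of the previous one. A repeater passes its input through three successive chains of copies, whose ends are $p$, $x$ and $o$, in this order. Its output $y$, placed at the centre of the tile, is a filter with inputs $\med(x,y,p)$, $p$, $o$.

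The first chain comes from the centre of the previous tile, so its delay is at least $H$. Each later chain is so long that its minimal delay exceeds the sum of the maximal delays of the earlier ones by $2^{k^3}H+10W_k$. By \eqref{eq:par} it suffices to fold the chains $2^{O(k^3)}$ times across the tile.

When a gate passes from a stretch of value $-v$ to a stretch of value $v$, the \emph{time} of this edge is the end of the first stretch. The edge is \emph{sharp} if the second stretch begins at most $2^{k^3}H$ later.

\begin{lemma}\label{lem:repeater}
On a $k$-calm set a repeater has the following properties.
\begin{enumerate}[(i)]
\item If its input equals $v\in\{-1,0,1\}$ on $[a,b]$, where $b\ge a+w/2$, then all its gates equal $v$ on $[a+w/2,b]$, and its output does so until $b+H$.
\item If its input has a sharp edge at time $t$ between stretches of length at least $w$, then its output has an edge at a time in $[t+H,t+w]$, which is completed within time $2^{O(k)}L_k$.
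\end{enumerate}
\end{lemma}

A wire passes from level $k+1$ to level $k$ as follows. It ends in a special copying gate, the \emph{exit}, which is $0$ in all other cells. The next wire reads the first replica of the exit, which we always put in slot $0$. By (ii), the edges it receives are sharp on level~$k$.

A \emph{node} is a monotone Boolean circuit of size $\rho^{O(1)}$ in a single cell, fed by wires. It is built from medians with the help of two input wires that will carry the constants $\pm1$. Its delay is less than $H$. By \textbf{(P)}, its output lies between the values of its function at the lower and at the upper bounds of its recent inputs. Hence, if all inputs that currently matter switch in the same direction, the output has a sharp edge within time $2H$ of the decisive input edge.

\subsubsection{Units}
A \emph{comb} is a chain of wires, its \emph{teeth}. At the end of each tooth there is a \emph{junction}, from which a short wire, a \emph{tap}, leads to a common node. A \emph{timer} consists of
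\begin{itemize}
\item $\rho^5$ \emph{coarse combs}, each with $\rho^{17}$ teeth of length $\lambda_s$, whose taps enter a \emph{threshold node};
\item a \emph{fine comb}, fed by the threshold node, with $\kappa^3n$ teeth of length $\Pi_s^{10}/(\rho\kappa^2)$, whose taps enter a \emph{selector node}.
\end{itemize}
Both nodes also have $O(\log\rho)$ \emph{control} wires. Each control bit is supplied together with its negation, so that decoding is monotone.

The threshold node stores which of its taps are \emph{active}. Each such bit, and its negation, is held in a latch $y=\med(y,a,b)$. The latch holds its value while $(a,b)=(-1,1)$ and is written when $a=b$. Control wires supply the number of a latch and two strobes, one for each value, and the number is changed only while the strobes are off. In this way all latches are rewritten with fixed values every $\rho^{O(1)}$ control steps.

Further control wires supply a number $M$. The threshold node outputs $1$ if at least $M$ active taps equal $1$. The selector node outputs the tap named by its control wires, and all its taps count as active. In both nodes we take the median of this output with the minimum and the maximum of the active taps. Thus the controls are irrelevant while the active taps agree.

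A \emph{unit} consists of $4n$ timers $P_i,P_i'$, $i\in\Z/2n\Z$, and an \emph{output node} that computes $\max_i\min(P_i,P_i')$. Its inputs are the beginnings of the coarse combs, the control wires and the constants. There are at most $\rho^{16}$ of them. Each is connected by an \emph{input wire} to its own unit of stage $s+1$, called a \emph{child}. The first stage has one unit, whose output wire ends at the origin. Hence stage $s$ has at most $\Pi_s^{16}$ units. In the last stage, the outputs of the first repeaters of the input wires are always forced. We call them the \emph{sources}.

\subsubsection{Layout}
The stages occupy consecutive vertical strips, from left to right. Stage $s$ is drawn without crossings on the grid of mesh $h=Q^3H$, as follows.

A node is drawn as a vertical bar, with the parts that feed it stacked above one another to its right. A comb is a serpentine whose teeth are horizontal hairpins pointing right, with the junctions at the left turns, next to the bar. A unit then has height $\rho^{O(1)}h$, and all its nodes lie within $\rho^{O(1)}h$ of its left side. Its output is at the top left and its inputs are on the right. The units of a stage are congruent and are stacked upwards from the horizontal axis.

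The $i$-th input of the stage, counted from below, goes right, then up, then right to the $i$-th unit of the next stage. Inputs with larger $i$ turn upwards earlier, so these wires do not cross. This routing needs length at most $\Pi_s^{17}Q^{C}\ll\lambda_s$. So every wire has length at most $3\lambda_s$, and wires other than teeth and input wires have at most $Q^4$ tiles.

The \emph{zone} of a bar, a junction or a connection between stages is its $h/10$-neighbourhood. The wires that enter a bar continue along it, sharing tiles, to the cell that holds the node. Every wire has at most $Q^4$ tiles in zones. Outside zones it is at distance at least $h/20$ from all other wires.

A cell can find its stage, and its position in a unit or on an input wire, by a bounded number of arithmetic operations on its address and look-ups in a list of $\rho^{O(1)}$ segments. The layout is therefore computed by a circuit of size $\rho^{O(1)}$, as required. The stages of level $k$ fit into one period of the address. They are repeated periodically, but by ``the antenna'' we mean only the copies described above. The other copies read exits that do not belong to the antenna.

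\subsubsection{Rest}
A signal gate of any level is \emph{live} if it belongs to the antenna, or serves to simulate or to carry the value of a live gate. Otherwise it is \emph{idle}. When the switches are set ideally, idle gates read only idle gates.

A run is \emph{at rest} at $(x,t)$ if, for each $k$, the antenna gates of level $k$ within five $k$-cells of $x$ have definite constant values during $[t-10W_k,t]$, and the three inputs of each filter among them agree.

\begin{lemma}\label{lem:rest}
In every run and at every point outside $\cB$, the static registers are ideal and the registers of idle gates are in the equilibrium state of value $0$. If moreover the run is at rest there, then the registers of live gates are in the equilibrium state determined by the values of the nearby antenna gates.
\end{lemma}

\subsection{Travel times}

\begin{proposition}\label{prop:wire}
For a wire of stage $s$ with repeaters $0,1,\dots,\ell$ there are numbers $m_0=0,m_1,\dots,m_\ell$, with $H\le m_{j+1}-m_j\le w$, that have the following property. Fix a run, $v\in\{\pm1\}$, and times $a<b\le a+2\lambda_{s+1}$ after its start. Outside an event of probability $L_k^C\delta_k$, if repeater $0$ has value $v$ on $[a,b]$, then each repeater $j$ has value $v$ on $[a+m_j+\sigma,\,b+m_j-\sigma]$.
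\end{proposition}

We call the $m_j$ \emph{nominal delays}. They depend neither on $v$ nor on the forcing. Nothing is assumed about the state of the wire at time $a$, so the proposition also covers recovery from earlier errors.

\subsection{Timetables}\label{sec:timetable}
A \emph{pattern} of stage $s$ is a function $v\colon\R\to\{\pm1\}$ with a constant value $v_i$ on each interval $[t_i,t_{i+1})$, where $t_i=t_0+iG_s$ and $t_0\in\R$ is arbitrary. Given a unit $U$ and a pattern, we prescribe nominal edges on all wires of $U$.

For $i\in\Z$, the timer $P_i$ is to rise at a time $\alpha_i$ and fall at $t_{i+n}-G_s/2$. The timer $P_i'$ is to fall at a time $\beta_i$ and rise at $t_{i+n}+G_s/2$. Here
\[
(\alpha_i,\beta_i)=\begin{cases}
(t_i,\ t_{i+1})&\text{if }v_i=1,\ v_{i-1}=-1,\\
(t_i-G_s/2,\ t_{i+1})&\text{if }v_i=1,\ v_{i-1}=1,\\
(t_i+G_s/2,\ t_i-G_s/2)&\text{if }v_i=-1.
\end{cases}
\]
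Then $\min(P_i,P_i')$ contributes the interval from $\alpha_i$ to $\beta_i$, which is empty in the third case. Consecutive contributions overlap, so the output node produces $v$.

Each timer thus has to emit alternating edges at times $t_j^*$ with $|t_j^*-\psi-jG_{s+1}|\le G_s$, for some $\psi$. Its \emph{critical times} are $c_j=\psi+jG_{s+1}-10\Delta$. For each of its coarse combs, consider the nominal delays from the child to the threshold node through the various taps, modulo $2G_{s+1}=2\rho\Delta$. At least $\rho^{16}/2$ of them lie in one arc of length $\Delta$, and we make these taps active. We give the child the alternating pattern whose edges nominally arrive through these taps within $\Delta$ of the $c_j$, with the required directions. The number of active taps of the threshold node is
\begin{equation}\label{eq:m}
m\ge\rho^{21}/2=\rho n^2/2 .
\end{equation}
The $j$-th edge nominally leaves the threshold node at $c_j$. The control children receive patterns, specified in Section~\ref{sec:proof-delivery}, whose edges nominally arrive only at the times $c_j+G_{s+1}/2$. We continue in the same way with the children.

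The \emph{tolerance} is $\Sigma_s$ for wires after the selectors and $5\Delta$ for all other wires of $U$, including its input wires. A wire \emph{follows the timetable} if its repeaters have the nominal values except within the tolerance of nominal edges, and these edges are sharp. Let $\cG(U,t)$ be the event that
\begin{itemize}
\item the $h$-neighbourhood of $U$ is $k$-calm during $[t-2\lambda_{s+1},t+2\lambda_{s+1}]$,
\item the latches of $U$ hold the intended values and its wires follow the timetable during $[t-\lambda_{s+1}/2,t+\lambda_{s+1}/2]$, and
\item $\cG(U',t)$ holds for all children $U'$.
\end{itemize}

\subsection{Independence and the delivery of patterns}
We define the \emph{parents} of a nominal edge. At a junction or a connection between stages, the parent is the incoming edge. At an output node, the parents are the timer edges with the same nominal time. For the $j$-th edge of a selector, they are the $j$-th edges on all its taps. For the $j$-th edge of a threshold node, they are the edges on all taps, active or not, that nominally arrive within $G_{s+1}/10$ of $c_j$. Inactive taps are included because faults on lower levels let them influence the timing.

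The \emph{tube} of an edge is the set of points within $Q$ tiles of a repeater of its wire, at times within twice the tolerance of its nominal passage there. Fix a timer, a critical time $c$, and timetables for the units above its coarse combs. For an active tap $i$, consider its edge near time $c$. Let $T_i$ be the first time after $c-G_{s+1}/2$ at which a fixed repeater midway between the zones of the junction and the node does not have the old value. Let $\cR_i$ be the union of the tube of this edge, up to that repeater, and the tubes of all its ancestors.

\begin{lemma}\label{lem:indep}
\begin{enumerate}[(i)]
\item The sets $\cR_1,\dots,\cR_m$ are disjoint.
\item Consider two runs, started before all times in $\cR_i$, with the same noise in $\cR_i$ and the same forcing of the sources above the child $U'$ that feeds tap $i$. Suppose that in both runs $\cG(U',c)$ holds, and that the comb of tap $i$ and its input wire satisfy the calmness and timetable conditions of $\cG(U,c)$. Then $T_i$ is the same in both runs.
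\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:delivery}
Start all runs at time $0$. There are numbers $q_s$, with $q_{Ak_0}\le0.01$ for every $k_1$, such that the following holds. For every unit $U$ of stage $s$ and every pattern there are a timetable and a forcing of the sources above $U$ such that, however the other sources are forced,
\[
\mathbb P(\cG(U,t))\ge1-q_s\qquad\text{for all }t\ge t(s,k_1).
\]
\end{proposition}

Theorem~\ref{thm:main} follows by letting $k_1\to\infty$, which moves the sources to infinity.

\section{Proofs}\label{sec:proofs}

\subsection{Sparseness of the faults}
\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $p_n$ be the probability of being $n$-bad. By independence, $p_{n+1}\le(5r_{n+1}/r_n)^6p_n^2$. Since $\sum_n2^{-n}\log(5r_{n+1}/r_n)<\infty$, we get $p_n\le e^{-2^n}$ for all $n$ once $p_{k_0}$ is small enough. The Borel--Cantelli lemma gives the local finiteness in (i).

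Among the $n$-bad points with no $(n+1)$-bad point within distance $r_{n+1}$, let $Z_n$ be a maximal subset with mutual distances larger than $6r_n$. If two of its points were within $r_{n+1}$ of each other, the point of $r_{n+1}\Z^3$ nearest to the first would be bad. So $Z_n$ is $r_{n+1}$-separated. Starting from a fault, move to a $k_0$-bad point within $r_{k_0}$, then to a $(k_0+1)$-bad point within $r_{k_0+1}$, and so on. By local finiteness this stops at some $n$, and the fault is then within $2r_n+6r_n$ of $Z_n$.

For (ii) we use the recursion of Gou\'er\'e \cite{Gou}. Let $\pi(r)$ be the supremum over $z$ of the probability that the balls of $\cB$ of radius at most $r$ connect $B(z,r)$ to the complement of $B(z,3r)$. This event depends only on the noise in $B(z,5r)$. Put $\phi(r)=\exp(-2^{(\log r)^{1/7}})$. Since $\log L_n=O(n^6)$, for $r\ge L_{k_0}/10$ the probability that a ball of radius larger than $r$ meets $B(z,300r)$ is at most
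\[
\sum_{n\colon L_n^{21}>r}CL_n^{63}e^{-2^n}\le\phi(r)^2 .
\]
If there is no such ball, a crossing at scale $100r$ yields crossings at scale $r$ around two points of fixed $r$-nets of the spheres of radii $150r$ and $250r$. These events are independent, so $\pi(100r)\le C\pi(r)^2+\phi(r)^2$. As $\pi(r)=0$ for $r<L_{k_0}^{21}$, induction gives $\pi(r)\le\phi(r)$. Now take $r=L_k/10$ and cover the given set by $L_k^{C}$ balls of radius $r$. The resulting bound $L_k^C\phi(L_k/10)$ is less than $\delta_k$.
\end{proof}

\subsection{Toom's rule with delays}
\begin{proof}[Proof of Lemma~\ref{lem:toom}]
Define $E_n\subset\Z^2\times[t_0,\infty)$ by recursion in time: a point belongs to $E_n$ if it lies in $\bigcup_{j\le n}B(Z_j,b_j)$ or has predecessors in $E_n$ at two different sites. Put $E_{k-1}=\emptyset$. The iterated predecessors of a point after time $t_0$ form a bounded set, so $E\subset\bigcup_nE_n$. We show by induction on $n$, and for fixed $n$ by induction on time in unit steps, that
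\[
Y:=E_n\setminus E_{n-1}\subset B(Z_n,K^2b_n).
\]

A point of $Y\setminus B(Z_n,b_n)$ has a predecessor in $Y$, since otherwise it would lie in $E_{n-1}$. Call it \emph{regular} if its distance from $E_{n-1}$ exceeds $K$. In that case it has predecessors in $Y$ at two different sites.

From $z\in Y\setminus B(Z_n,b_n)$ we follow three paths of predecessors in $Y$ until they reach $B(Z_n,b_n)$. At regular points the first path avoids the step $e_1$, the second avoids $e_2$, and the third avoids the step $0$. By the induction on time and the separation of $Z_n$, all three end in the same ball $B(z',b_n)$. Let $u$ be the time of $z$ minus that of $z'$, and let $(a_1,a_2)$ be the spatial part of $z'-z$.

A non-regular point lies in $B(Z_j,2K^2b_j)$ for some $j<n$. A path has speed at most one and lasts at most $u+b_n$. It therefore meets at most $1+2(u+b_n)/s_j$ of these balls, and it has at most $5K^2b_j$ points in each. So the number of its non-regular points is at most
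\[
e=10K^{-2}(u+2b_n).
\]
The first two paths give $a_1,a_2\le e+b_n$. The third has at least $(u-b_n)/K$ steps, so $a_1+a_2\ge(u-b_n)/K-e-2b_n$. Hence $(u-b_n)/K\le3e+4b_n$, which implies $u\le10Kb_n$. Finally $|z-z'|\le u+2b_n\le K^2b_n$.
\end{proof}

\subsection{Correctness of the hierarchy}
\begin{proof}[Proof of Proposition~\ref{prop:hierarchy}]
Suppose that the rules of level $k$ hold outside $\bigcup_{n\ge k}B(Z_n,a_kr_n)$, where $a_k\le2^{O(k^2)}$. For $k=k_0$ this is true with $a_{k_0}=8$.

\emph{Addresses and programs.} Choose $K=2^{O(k)}$ so that the delay of an address update, and of the circuits that steer lines and tracks, is at most $KL_k$, and the delay of a program update is at most $KL_{k+1}$. The two updates have delays at least $L_k$ and $L_{k+1}$ respectively. By \textbf{(P)}, a bitwise majority is ideal if two of its three words are. We apply Lemma~\ref{lem:toom} to the non-ideal addresses, in units of $L_k$. It shows that all points within $2KL_k$ of a violated rule or a wrong address lie in the balls
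\[
B(z,K^3a_kr_n),\qquad z\in Z_n,\ n\ge k,
\]
which we call \emph{disturbed}.

Fix $j$, and discard those $z\in Z_k$ whose disturbed ball meets no row and no column of index $j$. We apply Lemma~\ref{lem:toom} to the errors of word $j$, in units of $L_{k+1}$, with radii $K^2L_{k+1}$ for $n=k$ and $K^4a_kr_n$ for $n>k$. In both applications the hypotheses hold because $\kappa_k$ exceeds every fixed power of $Ka_k$. We conclude that word $j$ and its lines are ideal, except within $K^5L_{k+1}$ of an undiscarded point of $Z_k$ or within $2K^6a_kr_n$ of some $Z_n$ with $n>k$. This proves the claim on addresses and programs. Put $a_{k+1}=K^7a_k$.

Consider a rule of level $k+1$ at a point outside $\bigcup_{n>k}B(Z_n,a_{k+1}r_n)$. It involves a region of diameter $O(W_{k+1})\ll r_{k+1}$, with $W_{k+1}$ as defined below. So at most one point of $Z_k$ affects it. The disturbed ball of this point is less than $\sqrt Q/2$ cells wide, and thus meets at most one used row and one used column. Hence at most two elements of the program are \emph{damaged}, in the sense that their outputs, or what others read from them, are arbitrary in the nearby blocks. All other elements work properly.

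\emph{Plain gates.} Suppose an input is at least $a$ on $[t-\theta_k-L_{k+1},t-L_{k+1}]$, and let $t'\in[t-\theta_k,t]$. Then seven of its replicas are at least $a$ throughout $[t'-\theta_k,t'-L_{k+1}]$, and five of these are read correctly. So every undamaged median of them is at least $a$. The same holds for upper bounds. At least seven replicas of the gate use no damaged element of their own. This gives \textbf{(P)} for any $\tau_{k+1}\ge2\theta_k$.

\emph{Stretchers.} By symmetry take $v=1$. A stretcher satisfies \textbf{(F1)} with $W'=CQW_k$ in place of $W_k$. Now let $p=1$ and $o=-1$. By \textbf{(P)} and \textbf{(F2)}, each link maps an interval of value $1$ and length at least $C\tau_k$ to such an interval whose left end is at most $C\tau_k$ later and whose right end is at least $D_k$ later. If the output is $\ne-1$ at $t$, then by \textbf{(F1)} so is the first filter at some time in $[t-CQW_k,t]$. By \textbf{(F3)} that filter emits a pulse, which the other links lengthen. Hence a stretcher, together with its connections, satisfies \textbf{(F1)}--\textbf{(F3)} with
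\[
\tau'=CQ\tau_k\ge\theta_k,\qquad D'=QD_k/2\gg\tau',\qquad W'=CQW_k .
\]
If the input of $\St^J$ is $1$ on $[a,b]$, where $b-a\ge C\tau'$, then the $j$-th term makes the output $1$ on $[a+Cj\tau',b+jD']$. These intervals overlap, so the output is $1$ on $[a+C\tau',b+JD']$. We take $C_0$ so large that $JD'\ge5W'$.

\emph{Filters.} Call a line or a leader \emph{healthy} if it contains no damaged element. At least seven lines are healthy, and so is at least one leader in each round.

Suppose that the healthy lines enter a round with a constant value $a$. Suppose also that $a=\pm1$ and $p=a$ or $o=a$, or else that $a=p=o=0$. Then the healthy $X_i$, $V_i$ and $Y_l$ equal $a$. If $o=a$, then $y_i=a$ on healthy lines, whatever the leaders do. If $p=a\ne0$, a healthy leader makes $Y_1\vee Y_2\vee Y_3=a$, and again $y_i=a$. This proves \textbf{(F1)} with memory $CJW'$.

Now let $p=1$ and $o=-1$. If the healthy $x_i$ are $1$ on $[a,b]$, where $b-a\ge C\tau'$, then \eqref{eq:round} shows that the healthy $y_i$ are $1$ on $[a+C\tau',b+D']$. After the remaining rounds and the final $\St^J$,
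\begin{equation}\label{eq:live}
\text{the healthy replicas are $1$ on }[a+C\tau',b+JD'].
\end{equation}
This gives \textbf{(F2)}.

For \textbf{(F3)}, suppose that the filter is $\ne-1$ at $t$. Then so is a healthy replica at some time in $[t-\theta_k,t]$. One of the three rounds is undamaged. By the argument for \textbf{(F1)}, applied to the parts after this round, one of its outputs is $\ne-1$ at some time in $[t-CJW',t]$. Hence so is one of its leaders $Y_l$, and therefore $Y_l=1$ on some interval $[t',t'+D']$ with $t-CJW'\le t'\le t+\tau'$.

By \textbf{(F1)} for $Y_l$, five of the $X_i$ are $\ne-1$ somewhere in $[t'-3W',t']$. By \textbf{(F3)}, each of them has a pulse of length $D'$ starting in $[t'-4W',t'+\tau']$. Since $JD'\ge5W'$, the five corresponding $V_i$ are $1$ on $[t'+C\tau',t'+D']$. Thus all outputs of this round are $1$ on an interval of this form, and \eqref{eq:live} applies.

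All rules therefore hold with
\[
\tau_{k+1}=C\tau',\qquad D_{k+1}=JD'/2,\qquad W_{k+1}=CJW'.
\]
From one level to the next, $\tau/L$ and $W/D$ grow by bounded factors, $W/L$ grows by a factor $2^{O(k)}$, and $D/\tau$ at least doubles if $C_0$ is large. This gives \eqref{eq:par}.
\end{proof}

\subsection{Repeaters and states of rest}
\begin{proof}[Proof of Lemma~\ref{lem:repeater}]
The trees of switches add delays of at most $k^C\tau_k\ll D_k$ per connection. Part (i) follows from \textbf{(P)} and \textbf{(F1)}, because $\med(v,y,v)=v$.

For (ii), let the edge be rising. By the choice of the chains, $p$, $x$ and $o$ switch in this order, with pauses of at least $10W_k$. While $p$ switches we have $x=o=-1$. So $y$ remains $-1$, by \textbf{(P)}, \textbf{(F1)} and induction on time in steps of $L_k$. While $x$ switches we have $p=1$ and $o=-1$. Once $y\ne-1$, rule \textbf{(F3)} gives a pulse of length $D_k$ that starts at most $\tau_k$ later. This pulse returns through $\med(x,y,p)$, and by \textbf{(F2)} it renews itself without a gap. This continues until $x=p=1$ has held for time $2W_k$. From then on, \textbf{(F1)} gives $y=1$ regardless of $o$.
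\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rest}]
We descend from level $k_1$, and say that a gate \emph{deviates} if it does not have the asserted value. Consider level $j$ in a region where its rules hold and its addresses and programs are ideal.

Each replica is computed, without feedback and with memory at most $W_{j+1}$, from medians of replicas of gates of level $j+1$. If the relevant gates of level $j+1$ do not deviate, then \textbf{(P)} and \textbf{(F1)} give the asserted value to all nine replicas, and then to all tracks and elements that read them. This uses level $j+1$ only within three blocks and time $3W_{j+1}$. For static and idle gates it uses only static and idle gates.

The idle gates of the antenna part are either switched off or belong to a translated copy of the stages of level $j$. Such a copy reads only idle exits. Its only loops are those of repeaters and latches, and these are reset by inputs $0$. So the copy is $0$ if its inputs have been $0$ for time $L_j^{20}$.

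Consequently, a deviation on level $j$ lies within $O(L_j^{20})$ of a deviation on level $j+1$ or of one of the exceptional balls in Proposition~\ref{prop:hierarchy} for level $j$. A chain of deviations of live gates stays in the region in which rest is assumed, so it cannot end at an antenna gate. Summing the distances, every deviating register lies within $L_n^{21}$ of some $Z_n$, hence in $\cB$.
\end{proof}

\subsection{Comparison of runs}\label{sec:compare}
The next two proofs use disagreement paths, in the spirit of \cite{BM}. Suppose two runs share their noise in some region. A point of this region at which they differ can be traced backwards in time along a path of such points, with nearest-neighbour jumps. The path continues until it reaches the boundary of the region, a site where the forcing differs, or the starting time of one of the runs. By Lemma~\ref{lem:rest}, where both runs are at rest with the same values, the path must lie in $\cB$. In a $k$-calm set it therefore cannot cover a distance $2L_k$ through such points.

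By \textbf{(M)}, the same tracing applies to \emph{violations} of the order between a lower and an upper run. These are the points at which the static registers differ, or at which another register of the lower run exceeds that of the upper run. Near a wire and outside zones, call a point \emph{safe} if the lower run is at rest with value $-1$ or the upper run is at rest with value $1$. The live registers are then minimal in the lower run, or maximal in the upper one, unless the point is in $\cB$. So a path of violations cannot cover a distance $2L_k$ through safe points. In particular, it cannot leave the wire sideways.

\subsection{Concentration of travel times}
\begin{proof}[Proof of Proposition~\ref{prop:wire}]
By \textbf{(S)} we may take $v=1$. Put $c=100\kappa$, so that $cH=100w$. Discard the tiles in zones and $2c$ further tiles at each end, and renumber the rest as $0,\dots,\ell$. We work on the event that a neighbourhood of the wire is $k$-calm at all times considered.

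The \emph{test run} $(i,u)$ has all sources forced to $0$, and repeater $i$ forced to $-1$ before time $u$ and to $1$ afterwards. It starts at time $u-10w$. Let $T_j(i,u)$ be the time of its edge at repeater $j\ge i$. By Lemma~\ref{lem:repeater}, consecutive $T_j$ differ by an amount in $[H,w]$. Off the calm event we truncate them successively so that this remains true. Near a tile $j\ge i+2$ the run is at rest except within time $3w$ of $T_j$. Define $m_j=\E\,T_j(0,0)$.

\emph{Step 1: restarting.} Let $T_j$ be the edge times of one test run, and let the test run $(i,u)$ be forced no further upstream and start no earlier. We claim that
\begin{equation}\label{eq:restart}
u\ge T_i+20w\ \Longrightarrow\ T_\ell\le T_\ell(i,u),\qquad
u\le T_i-20w\ \Longrightarrow\ T_\ell\ge T_\ell(i,u).
\end{equation}
This is clear if $\ell<i+10$. Otherwise, take as the lower run the one whose edge is later at $i$. Around tile $i+5$ all times are safe, because the upper edge has passed before the lower one arrives. All tiles beyond it are safe during $[u-10w,u]$. Tile $\ell+c$ is safe until time $w$ after the lower edge has reached $\ell$. A path of violations starting at repeater $\ell$ up to that time would have to cross one of these three regions. So there is no such violation, and \eqref{eq:restart} follows.

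\emph{Step 2: a martingale.} Put $e_i=\E\,T_\ell(i,0)$, and $e_i=0$ for $i>\ell$. Taking expectations in \eqref{eq:restart} gives $e_i\le e_j+(j-i+21)w$ for $j\ge i$, and $e_i\ge e_j-w$ for $j\ge i+c$. Together these imply
\begin{equation}\label{eq:lip}
|e_i-e_j|\le C(|i-j|+\kappa)w .
\end{equation}
Consider the test run $(0,0)$, and let $\cF_t$ be generated by the noise up to time $t$. For $0\le t<T_\ell$, let $I$ be the first index with $T_I>t$. We apply \eqref{eq:restart} with the test runs $(I,t+21w)$ and, if $I+c\le\ell$, $(I+c,t+10w)$. Given $I$, these use only noise after time $t$. Hence
\[
t+e_{I+c}-w\le\E[T_\ell\mid\cF_t]\le t+e_I+22w ,
\]
provided that the conditional probability of non-calmness is at most $L_k^{-20}$. By Markov's inequality this proviso holds at all relevant $t\in w\N$, outside an event of probability $L_k^C\delta_k$.

During a time step $w$ the index $I$ increases by at most $\kappa+1$. By \eqref{eq:lip}, outside the exceptional event the martingale $\E[T_\ell\mid\cF_t]$, $t\in w\N$, has increments $O(\kappa w)$. It starts within $O(\kappa w)$ of its mean and is constant after $\ell+1$ steps. Truncate the increments at $C\kappa w$ and recentre them. As $T_\ell\le L_k^{20}$, this changes the martingale by at most $L_k^C\delta_k$ in $L^1$. Now apply Azuma's inequality, and argue in the same way for each $j\le\ell$ in place of $\ell$. Outside an event of probability $L_k^C\delta_k$ we obtain
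\begin{equation}\label{eq:azuma}
\max_{j\le\ell}|T_j(0,0)-m_j|\le\sigma':=Qw\sqrt\ell .
\end{equation}
By \textbf{(S)}, falling test runs satisfy \eqref{eq:azuma} with the same $m_j$. Starting a test run earlier does not change its edge times on the calm event. Indeed, the two versions are at rest with equal values before the step, upstream of the forced tile, and at tile $\ell+c$ until an edge has reached $\ell$.

\emph{Step 3: arbitrary runs.} Suppose that repeater $0$ of the given run is $1$ on $[u-4\sigma',u+4\sigma']$, where $u\in w\Z$. Take the rising test run $(0,u-3\sigma')$ and the falling test run $(0,u+3\sigma')$, started at the same time, and assume that both satisfy \eqref{eq:azuma} after a time shift. Near tile $j$ both are at rest with value $1$ within time $3\sigma'/2$ of $u+m_j$. By Section~\ref{sec:compare} they coincide there within time $\sigma'$ of $u+m_j$. So we may use the rising run before the times $u+m_j$ and the falling run after them. The resulting \emph{pulse} obeys the dynamics along the wire, beyond the forced tile and up to time $u+m_\ell-4\sigma'$.

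We compare the pulse, as the lower run, with the given run. The initial time layer is safe. Tile $5$ is always safe, since the given run rests at $1$ there while the pulse passes. Tile $\ell$ is safe until $u+m_\ell-5\sigma'$. Hence, for all $j\ge10$ with $m_j\le m_\ell-5\sigma'$, repeater $j$ of the given run is $1$ on $[u+m_j-w,u+m_j]$.

A union bound over $u$ proves the assertion for these $j$, with error $5\sigma'$. There remain $O(\sigma'/H+Q^4)$ tiles at the two ends, including the discarded ones, across which we extend $m_j$ with increments $H$. On these tiles Lemma~\ref{lem:repeater}(i) costs at most $w$ each. Since $\ell H\le3\lambda_s$ and $H\le Q\Pi_s$, the total error $O(\kappa\sigma'+Q^4w)$ is at most $\sigma$.
\end{proof}

\subsection{Independence of the edges}
\begin{proof}[Proof of Lemma~\ref{lem:indep}]
\emph{Ad (i).} We show by downward induction on $s$ that two distinct output edges of a unit, at most $\lambda_s/2$ apart, have disjoint unions of tubes of themselves and their ancestors.

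On the output wire and in the zone of the output node these tubes are disjoint, since $G_s\gg\Sigma_s$. Apart from that zone, different timers and the units above them are disjoint in space. So consider edges number $j\ne j'$ of the same timer. Their ancestors in the fine comb and in the zone of the threshold node are at least $G_{s+1}/2$ apart in time, because the fine comb has total nominal delay at most $\kappa^2\Delta\ll G_{s+1}$.

An edge of a child reaches different taps at nominal times at least $\lambda_s-\sigma$ apart, while $G_{s+1}\le|c_j-c_{j'}|\le\lambda_s/2+2G_s$. So no edge of a child is an ancestor of both. Distinct edges of a child are $G_{s+1}\gg\Delta$ apart all along the comb. Finally, all edges of children that occur here lie in a time interval of length $O(\rho^{17}\kappa\lambda_s)\le\lambda_{s+1}/2$, so the induction hypothesis applies to them.

For the same reason, different active taps at one critical time descend from different edges of children, all within time $\lambda_{s+1}/2$. Their tubes were cut off before the zone of the threshold node. This proves (i).

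\emph{Ad (ii).} Call a repeater a \emph{checkpoint} for an edge of $\cR_i$ if the edge passes it, unless it lies in the zone of a node which the edge is about to enter. On tap $i$ we stop at the repeater that defines $T_i$. Suppose that some edge passes some checkpoint at different times in the two runs, and let $t$ be the earliest of all such passage times. The runs then differ at that repeater at time $t$ or shortly before. We trace this difference backwards as in Section~\ref{sec:compare}.

As long as the path is at least one tile inside $\cR_i$, it can be continued. Moreover, the sets $\cB$ of the two runs coincide along it, because by calmness their balls there are small and are determined by the noise in $\cR_i$. Before time $t$, each edge of $\cR_i$ has passed the same checkpoints at the same times in both runs. So, outside the zones of nodes, both runs are at rest with equal values except within $O(\kappa)$ tiles of the current position of the edge. The path must therefore accompany the edge back to the beginning of its wire.

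At a junction the path can stray only $O(\kappa)$ tiles into the other branch, since in neither run has the edge yet travelled further. This is inside the tube, and the path must then follow the parent. It also follows the parent at a connection between stages.

In the zone of a node, the path can remain only while an edge is in or next to the zone in one of the runs. At all other times the inputs and latches of the node agree, and both runs are at rest. By the timetable, the only edges that can be there within time $2\sigma$ of the departure of the outgoing edge are that edge and its parents. There are $\rho^{O(1)}$ parents. Those that have arrived entered the zone at the same time in both runs, and each stays for time $O(Q^4w)$. By \eqref{eq:scales}, the path leaves the zone within time $\sigma$, along a parent.

Thus the path stays inside $\cR_i$ and reaches a source. There the forcing is the same in both runs, and both are at rest with equal values before the forced edge. The path cannot be continued, which is a contradiction.
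\end{proof}

\subsection{Delivery of patterns}\label{sec:proof-delivery}
\begin{proof}[Proof of Proposition~\ref{prop:delivery}]
We use downward induction on $s$. In the last stage the sources play the role of the children. We force them to equal their patterns and put $q_{s+1}=0$.

Give the children that feed coarse combs the patterns of Section~\ref{sec:timetable}, with the forcing provided by the induction hypothesis. By Proposition~\ref{prop:wire}, Lemma~\ref{lem:repeater}(ii) and \eqref{eq:scales}, outside an event of probability $L_k^C(q_{s+1}+\delta_k)$ their edges remain sharp and stay within $\Sigma_{s+1}+\rho^{O(1)}\sigma<2\Delta$ of their nominal times along the combs, during any given late time interval of length $2\lambda_{s+1}$. We may assume that this probability is small, since otherwise the bound \eqref{eq:rec} below is trivial.

Fix a timer and a late critical time $c_j$. For each active tap $i$, construct a new run as follows. Keep the noise in $\cR_i$ and resample it elsewhere, independently for different $i$. Keep the forcing above the child that feeds tap $i$, and force all other sources to $0$. Let $T_i'$ be the value of $T_i$ in this run. By Lemma~\ref{lem:indep}(i) the $T_i'$ are independent. Their laws do not depend on the control patterns, which are still to be chosen. The induction hypothesis applies to both runs, so Lemma~\ref{lem:indep}(ii) gives
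\[
\mathbb P(T_i\ne T_i')\le L_k^C(q_{s+1}+\delta_k).
\]

Let $F$ be the average of the distribution functions of the $T_i'$. It gives mass at least $1/2$ to $(c_j-3\Delta,c_j+3\Delta]$. Since $\Delta=n\Sigma_s$, some subinterval $(y_j,y_j']$ of length $\Sigma_s/100$ has mass at least $1/(1200n)$. Put
\[
M_j=\big\lceil m\,(F(y_j)+F(y_j'))/2\big\rceil .
\]
By Hoeffding's inequality and \eqref{eq:m}, the $M_j$-th smallest of the $T_i'$ lies in $(y_j,y_j']$, except with probability at most $2\exp(-m/(Cn^2))\le\delta_k$.

Each tooth of the fine comb has nominal delay between $\Sigma_s/(2\kappa^2)$ and $\Sigma_s/\kappa$, so the total is at least $\kappa\Delta/2$. As $t_j^*-y_j\in[6\Delta,14\Delta]$, some fine tap has a nominal delay within $\Sigma_s/100$ of $t_j^*-y_j$. We choose the control patterns so that, around $c_j$, they name this tap and the number $M_j$. They also keep rewriting the latches and supply the constants. For early $j$ the choice of tap and of $M_j$ is arbitrary. These are deterministic patterns of stage $s+1$, and their phases can be chosen to give the required arrival times. The induction hypothesis and Proposition~\ref{prop:wire} deliver them.

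Outside the exceptional events, the controls change only while the active taps of their node agree. The $j$-th edge of the threshold node is then sharp and lies within $\sigma$ of $(y_j,y_j']$. Applying Proposition~\ref{prop:wire} along the fine comb, the $j$-th edge of the timer is sharp and lies within $\Sigma_s/50+\rho^{O(1)}\sigma<\Sigma_s/2$ of $t_j^*$. Hence the output wire follows the pattern with tolerance $\Sigma_s$.

The total delay through $U$ and the rewriting cycle of the latches are both much shorter than $\lambda_{s+1}$. A union bound over all children, wires and edges in $[t-\lambda_{s+1},t+\lambda_{s+1}]$ therefore shows that we may take
\begin{equation}\label{eq:rec}
q_s=L_k^C(q_{s+1}+\delta_k).
\end{equation}
There are $A$ stages per level, and $\log L_k=O(k^6)$. So, uniformly in $k_1$,
\[
q_{Ak_0}\le A\sum_{k\ge k_0}\exp\big(Ck^7-2^{\sqrt k}\big)\le0.01 .\qedhere
\]
\end{proof}

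\subsection{Removing the sources}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\chi$ be the output register of the last repeater of the antenna, which is a gate of level $k_0$ at the origin. Rescale time so that $G:=G_{Ak_0}$ ranges over $[1/2,1]$ as $\gamma$ ranges over $[1,2]$. Then $\Sigma_{Ak_0}<1/100$.

Fix a pattern $v$ of the first stage, and let $\mu_t^{k_1}$ be the law at time $t$ of the run from Proposition~\ref{prop:delivery}. For all late $t$ at distance at least $1/100$ from the jumps of $v$,
\begin{equation}\label{eq:display}
\mu_t^{k_1}[\chi(\eta_0)=v(t)]\ge0.99 .
\end{equation}
The distance from the origin to the forced sites tends to infinity with $k_1$. By finite speed of propagation, for every local $f$ and $s\ge0$,
\begin{equation}\label{eq:speed}
\sup_{t\ge0}\big|\mu^{k_1}_{t+s}(f)-\mu_t^{k_1}(S(s)f)\big|\longrightarrow0\qquad\text{as }k_1\to\infty .
\end{equation}

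\emph{Ad (a).} Given $T\ge1$, choose $\gamma$ so that $T/2$ is a multiple of $G$. Let $v$ be $T$-periodic, equal to $1$ on $[0,T/2)$ and to $-1$ on $[T/2,T)$. Average $\mu^{k_1}_{jT}$ over $k_1$ consecutive late integers $j$, and let $\nu_0$ be a weak limit point of these averages as $k_1\to\infty$. By \eqref{eq:speed} and the Feller property, $\nu_0S(T)=\nu_0$. Extend $\nu_t=\nu_0S(t)$ periodically to $t\in\R$. These measures satisfy \eqref{eq:display}.

If the minimal period were not $T$, then $T/j$ would be a period for some $j\ge2$, and there would be a period in $[T/3,T/2]$. It would map $T/4$ into $[7T/12,3T/4]$, contradicting \eqref{eq:display}.

\emph{Ad (b).} Take $G=1$ and a sequence $(u_j)_{j\ge0}$ in which every finite word in $\{\pm1\}$ occurs infinitely often. For each $k_1$ choose a late time $t$ and a pattern that equals $u_j$ on $[t+j-\frac12,t+j+\frac12)$. Let $\mu$ be a limit point of the laws $\mu_t^{k_1}$. By \eqref{eq:display} and \eqref{eq:speed}, $\mu S(j)[\chi(\eta_0)=u_j]\ge0.99$ for all $j$. Given $(v_j)$, choose $j_l\to\infty$ such that $u_{j_l+j}=v_j$ for $j\le l$. Any limit point $\nu$ of $\mu S(j_l)$ has the required property.

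Finally, take $v_0=1$ and $v_j=-1$ for $j\ge1$. If the corresponding $\nu$ were in $\mathscr O$, then $\nu S(j)$ would return arbitrarily close to $\nu$ at positive integer times, which is impossible. So $\mathscr O\ne\mathscr A$.
\end{proof}

\section{Outlook and open problems}\label{sec:outlook}

\subsection*{Translation-invariant orbits}
The antenna serves a single site. To serve a positive density of sites, its wires would have to cross many others. At a crossing, faults on low levels let one signal affect the travel time of the other, and our independence argument breaks down. The predictions of \cite{GMSB} for spatially homogeneous oscillations are therefore not contradicted. Can a finite-range system on $\Z^2$ have a non-trivial periodic orbit of translation-invariant measures?

\subsection*{Uniqueness of the stationary measure}
Our construction stores its programs in the initial state and so relies on the coexistence of many phases. We do not know whether periodic orbits, finite range and a unique translation-invariant stationary measure can occur together.

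\subsection*{Stability and simpler examples}
The proof works for all sufficiently small $\varepsilon>0$, but it uses the exact properties \textbf{(M)} and \textbf{(S)}. It would be interesting to find an open set of finite-range rates with periodic orbits, or an example with a small local state space.

\end{document}
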